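\documentclass[11pt]{article}
\usepackage[margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1.}}

\title{\textbf{On the maximum overhang of a stack of blocks}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stack of $n$ identical frictionless blocks of unit length can reach a distance of order $n^{1/3}$ beyond the edge of a table. We prove that the maximum overhang is asymptotic to $c_*n^{1/3}$, and we identify $c_*\approx1.23$ through a scalar differential equation. The proof uses potential functions and a continuum limit, as for the Root embedding with many marginals.
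\end{abstract}

\section{Introduction}

The overhang problem, which dates from the nineteenth century, asks for the largest distance $D(n)$ by which a balanced stack of $n$ identical blocks can extend beyond the edge of a table. With one block per level, the answer is $\frac12\sum_{k\le n}1/k$. Counterweights do better, see Hall \cite{Hall}. Paterson and Zwick \cite{PZ} built stacks with overhang about $0.57\,n^{1/3}$, and their numerical experiments suggest that about $1.02\,n^{1/3}$ is attainable. Paterson, Peres, Thorup, Winkler and Zwick \cite{PPTWZ} proved that $D(n)\le6n^{1/3}$, and left open the determination of the asymptotic constant. To our knowledge, it was not known that $D(n)/n^{1/3}$ converges.

The upper bound of \cite{PPTWZ} treats the forces in a stack as a mass distribution on the line. Each block rearranges this mass inside a unit interval and preserves its barycentre. Florescu, Peres and R\'acz \cite{FPR} study related controlled diffusions on graphs. Pushing the mass of an interval to its endpoints is also the elementary step of the Chacon--Walsh solution \cite{CW} of the Skorokhod embedding problem. So a stack resembles an embedding with many successive stages.

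For the Root embedding, the limit of many stages was studied by Richard, Tan and Touzi \cite{RTT}, building on Cox, Ob{\l}\'oj and Touzi \cite{COT}. They leave aside the geometry of the barriers and work with the potential function. By time reversal, this function is the value of an iterated optimal stopping problem. That problem passes to the limit, where it is described by a variational inequality.

Following them, we use potential functions and a continuum limit, and obtain the exact asymptotics of $D(n)$. Our backward recursion over the blocks resembles their time reversal. No theorem of \cite{COT,RTT} is needed. In our setting the stages must be optimized as well, and three further arguments are required. First, we sharpen the inequality between spread and second moment of \cite{PPTWZ} by counting the kinks of the value function. Second, we solve the limit problem, which involves a one-parameter family of obstacle problems. Third, we turn its solution into actual stacks. These consist of walls whose blocks are separated by gaps of length $1/3$, and of large voids crossed by thin piers.

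Section \ref{sec:main} states the results. Section \ref{sec:finite} treats finite stacks and their limit. Section \ref{sec:proofs} solves the limit problem and constructs the stacks. Section \ref{sec:disc} discusses the value of the constant and the structure of good stacks.

\section{Problem formulation and main results}\label{sec:main}

We use the model of \cite{PZ,PPTWZ}. Blocks have unit length and unit weight, and all forces are vertical.

\begin{definition}
(i) A \emph{stack} is a finite family of blocks $I_i\times[k_i-1,k_i]$ with disjoint interiors, where $I_i=[z_i-\frac12,z_i+\frac12]$ and the level $k_i$ is a positive integer. The table is $(-\infty,0]\times\{0\}$. The \emph{overhang} is $\max_i z_i+\frac12$.

(ii) A \emph{system of forces} consists of finitely many non-negative numbers, each attached to a point where the lower face of a block touches the table or the upper face of another block. Let $\alpha_i$ and $\beta_i$ be the measures on $I_i$ formed by the forces on the lower and on the upper face of block $i$. The stack is \emph{balanced} if some system of forces satisfies
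\begin{equation}\label{eq:bal}
\alpha_i(\ell)=\beta_i(\ell)+\ell(z_i)\qquad\text{for all $i$ and all affine functions $\ell$.}
\end{equation}

(iii) $D(n)$ is the supremum of the overhangs of balanced stacks with $n$ blocks.
\end{definition}

Spare blocks can lie on the table, so $D$ is non-decreasing. The earlier bounds are as follows; we do not use them.

\begin{theorem*}[\cite{PZ,PPTWZ}]
$(3n/16)^{1/3}-O(1)\le D(n)\le6n^{1/3}$.
\end{theorem*}

For $q,a\ge0$ with $q+a>0$, let
\[
M(q,a):=\frac{\int_q^{q+1}s^{2/3}(s+a)^{-3/2}\,ds}{\int_q^{q+1}s^{-1/3}(s+a)^{-3/2}\,ds}.
\]
This is the mean of a decreasing density on $[q,q+1]$, so $q<M<q+\frac12$. Consider the equation
\begin{equation}\label{eq:ode}
\frac{da}{dq}=1+\frac{2a}{M(q,a)}\quad(q>0),\qquad a(0+)=0.
\end{equation}

\begin{theorem}\label{th:main}
{\rm(i)} Equation \eqref{eq:ode} has a unique positive solution, and the limit
\[
c_*:=\Big(\frac92\lim_{q\to\infty}\frac{q^2}{a(q)}\Big)^{1/3}
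\]
exists in $(0,\infty)$.

\noindent{\rm(ii)} $D(n)/n^{1/3}\to c_*$ as $n\to\infty$.

\noindent{\rm(iii)} $\frac32\le c_*^3\le\frac94$. In particular $1.144<c_*<1.311$.
\end{theorem}

A rough quadrature of \eqref{eq:ode} gives $c_*\approx1.23$. This decimal value comes with no certified error bound and is not used in the proofs.

We next describe the limit problem. Throughout the paper,
\[
\kappa:=\tfrac4{27},\qquad u(y):=\tfrac23y^{3/2},\qquad
\J_\lambda(f,g):=\int\Big[\tfrac12(f'^2-g'^2)+\lambda\big(u(f)-u(g)\big)\Big]dx .
\]
Let $f:(-\infty,d)\to\R_+$ be convex and non-decreasing. Call $g$ \emph{admissible} for $f$ if $0\le g\le f$ and $f-g$ is Lipschitz with compact support in $(-\infty,d)$. Define
\[
G_\lambda(f):=\sup_{g\text{ admissible}}\J_\lambda(f,g),\qquad
K(f):=\int_0^\infty\frac{2\,G_\lambda(f)}{\kappa\lambda^3}\,d\lambda .
\]
Thus $G_\lambda(f)\ge0$ is the value of an obstacle problem with upper obstacle $f$. Let $\Cc$ be the class of such $f$ with $d=1$ and $f(0)=1$.

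\begin{theorem}\label{th:var}
{\rm(i)} Consider a sequence of balanced stacks, with $n\to\infty$ blocks and overhang $D>0$, along which $n/D^3$ has a finite limit. Then $K(f)\le\lim n/D^3$ for some $f\in\Cc$.

\noindent{\rm(ii)} $\min_{f\in\Cc}K(f)=c_*^{-3}$.
\end{theorem}

\section{The stopping problem of a finite stack and its limit}\label{sec:finite}

\subsection{Time reversal for a finite stack}

Fix a balanced stack with $n$ blocks and overhang $D>0$. The reaction of the table spreads upwards through the blocks. We go through them in the reverse order, so we number them with $k_1\ge\dots\ge k_n$. On $(-\infty,D]$, start from the potential kernel $\phi_0(x):=(x-D+1)^+$ and set
\[
\phi_i(x):=\sup_\theta\mathbb{E}\big[\phi_{i-1}(x+B_\theta)\big].
\]
Here $B$ is a Brownian motion, and $\theta$ ranges over the stopping times not exceeding the exit time of $x+B$ from the interior of $I_i$. By convexity it is optimal to wait. Hence \emph{$\phi_i$ is obtained from $\phi_{i-1}$ by replacing its graph over $I_i$ with the chord}. The $\phi_i$ are convex, non-decreasing and piecewise affine, and $0\le\phi_0\le\dots\le\phi_n\le1$.

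\begin{proposition}\label{prop:rev}
We have $\frac12\le\sum_{i=1}^n\phi_i(z_i)\le n\,\phi_n(0)$.
\end{proposition}

\begin{proof}
A block that realizes the overhang has $\phi_i(z_i)\ge\frac12$. Next, $\nu_i:=\sum_{j\le i}(\alpha_j-\beta_j)$ collects the forces exerted by blocks $1,\dots,i$ on the other blocks and on the table, so $\nu_i\ge0$. Since $\phi_i$ is affine on $I_i$, \eqref{eq:bal} gives
\[
\nu_i(\phi_i)=\nu_{i-1}(\phi_i)+\phi_i(z_i)\ge\nu_{i-1}(\phi_{i-1})+\phi_i(z_i).
\]
Finally, $\nu_n$ has mass $n$ and is carried by $(-\infty,0]$, so $\nu_n(\phi_n)\le n\phi_n(0)$.
\end{proof}

\subsection{The limit of many blocks (Theorem \ref{th:var}.(i))}\label{sec:limit}

\step{1 (scaling)} Let $x^*$ maximize $\phi_n(x)(D-x)^4$ on $[0,D]$, and put $\eps:=1/(D-x^*)\ge1/D$. By Proposition \ref{prop:rev},
\[
\eps^{-4}\ge\phi_n(x^*)\eps^{-4}\ge\phi_n(0)D^4\ge D^4/(2n)\longrightarrow\infty .
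\]
Set $f_i(x):=\phi_i(x^*+x/\eps)/\phi_n(x^*)$ for $x\le1$. From now on $I_i$ and $z_i$ denote the rescaled intervals, of length $\eps$, and their centres. Proposition \ref{prop:rev} gives
\begin{equation}\label{eq:Sigma}
\Sigma:=\eps^3\sum_if_i(z_i)\le\frac{n}{\eps D^4}\le\frac n{D^3}.
\end{equation}
We have $f_n(0)=1$ and $f_n(x)\le(1-x)^{-4}$ on $[0,1)$. By convexity, all the $f_i$ are uniformly bounded and uniformly Lipschitz on compact subsets of $(-\infty,1)$. Along a subsequence, $f_n\to f\in\Cc$ locally uniformly, and $f_n'\to f'$ a.e.

\step{2 (one block)} Let $w:=f_i-f_{i-1}$. Let $b_i^-\le b_i^+$ be the values of $f_i$ at the ends of $I_i$, and let $j_i$ be the number of kinks of $f_{i-1}$ in the interior of $I_i$. Then $w'$ is constant on $j_i+1$ subintervals, of lengths $\eps_0,\dots,\eps_{j_i}$. In $\int w=-\int(x-z_i)w'$ we may replace $x-z_i$ by its average on each of them. The Cauchy--Schwarz inequality then gives
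\begin{equation}\label{eq:cap}
\Big(\int w\Big)^2\le\frac{\eps^3-\sum_k\eps_k^3}{12}\int w'^2\le\frac{\eps^3}{12}\Big(1-\frac1{(j_i+1)^2}\Big)\int w'^2 .
\end{equation}
Without the factor containing $j_i$, this is the spread inequality of \cite{PPTWZ}, written for potentials.

As $f_i$ is affine on $I_i$, we have $\J_\lambda(f_i,f_{i-1})\le\lambda\sqrt{b_i^+}\int w-\frac12\int w'^2$. Also $\int_0^\infty\lambda^{-3}(\lambda A-A'/2)^+d\lambda=A^2/A'$ for $A,A'>0$. Therefore
\begin{equation}\label{eq:one}
\int_0^\infty\frac{2\,\J_\lambda(f_i,f_{i-1})^+}{\kappa\lambda^3}\,d\lambda
\le\eps^3b_i^+\,\frac98\Big(1-\frac1{(j_i+1)^2}\Big)\le\eps^3b_i^+\Big(\frac56+\frac{j_i}{12}\Big).
\end{equation}
The last step bounds a concave function of $j_i$ by its tangent at $2$.

\step{3 (counting kinks)} Let $\mathcal K_i$ be the sum of the values of $f_i$ at its kinks, so that $\mathcal K_0=0$. Block $i$ removes $j_i$ kinks, each of height at least $b_i^-$. It can create kinks only at the two ends of $I_i$, whose heights add up to $2f_i(z_i)$. All other heights are unchanged. Hence $\mathcal K_i\le\mathcal K_{i-1}-j_ib_i^-+2f_i(z_i)$, and
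\[
\sum_ij_ib_i^-\le2\sum_if_i(z_i).
\]
Call $i$ \emph{good} if $b_i^+\le(1+\sqrt\eps)b_i^-$, and put $S_\lambda:=\sum_{i\text{ good}}\J_\lambda(f_i,f_{i-1})^+$. Summing \eqref{eq:one}, we get
\begin{equation}\label{eq:S}
\int_0^\infty\frac{2S_\lambda}{\kappa\lambda^3}\,d\lambda\le(1+\sqrt\eps)\,\Sigma .
\end{equation}

\step{4 (the obstacle problem)} By \eqref{eq:Sigma}, \eqref{eq:S} and Fatou's lemma, it suffices to prove that $\liminf S_\lambda\ge\J_\lambda(f,g)$ for each $\lambda$ and each admissible $g$.

Let $Q\subset(-\infty,1)$ be a compact interval whose interior contains the support of $f-g$. In this step, all integrals in $x$ are over $Q$. Fix $\delta>0$ and put $g_s:=g+s$ for $s\in[\delta,2\delta]$. The constants $C$ below do not depend on $n$, $i$ or $s$. For large $n$, we have $f_0=0$ on $Q$, and $f_n<g_\delta$ within distance $\eps$ of the ends of $Q$. Thus
\[
\J_\lambda(f_n\vee g_s,g_s)=\sum_{i\in\mathcal I}\J_\lambda(f_i\vee g_s,f_{i-1}\vee g_s),\qquad
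\mathcal I:=\{i:\ I_i\subset Q,\ b_i^+\ge\delta\}.
\]
For $i\in\mathcal I$ we have $b_i^+-b_i^-\le C\eps$. So these indices are good, and by \eqref{eq:Sigma} there are at most $C\eps^{-3}$ of them.

The $i$-th term vanishes if $s\ge\max_{I_i}(f_i-g)$. It equals $\J_\lambda(f_i,f_{i-1})$ if $s\le\min_{I_i}(f_{i-1}-g)$. The remaining $s$ form an interval of length at most $C\eps$. For those $s$, put $w:=f_i\vee g_s-f_{i-1}\vee g_s$. This function vanishes outside the interior of $I_i$, and $f_i\vee g_s=f_i$ is affine on each component of $\{w>0\}$. By the Poincar\'e inequality, the term is at most $C\int w-\frac12\int w'^2\le C\eps^3$. Averaging over $s$ gives
\[
\frac1\delta\int_\delta^{2\delta}\J_\lambda(f_n\vee g_s,g_s)\,ds\le S_\lambda+C\eps .
\]
The set $\{f=g_s\}$ is null for all but countably many $s$. By dominated convergence, we may let $n\to\infty$ and then $\delta\to0$. The left side tends to $\J_\lambda(f,g)$. \qed

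\section{Proof of Theorems \ref{th:main}.(i)--(ii) and \ref{th:var}.(ii)}\label{sec:proofs}

\subsection{The extremal family (Theorem \ref{th:main}.(i))}

For $q,a\le1$, the numerator of $M$ is bounded below, and its denominator is at most $\int_0^\infty t^{-1/3}(t+q+a)^{-3/2}dt=C(q+a)^{-5/6}$. So $1/M\le C(q+a)^{-5/6}$. The right side of \eqref{eq:ode} therefore extends continuously to the origin, and Peano's theorem gives a local solution. Since $|\partial_a\log M|\le\frac3{2(q+a)}$, we have $|\partial_a(a/M)|\le Cq^{-5/6}$ near the origin. This bound is integrable, so Gronwall's lemma gives uniqueness. The solution is global because $M>q$.

The map $q\mapsto\lambda:=\exp\big(-\int_0^qds/M(s,a(s))\big)$ is a decreasing bijection from $(0,\infty)$ onto $(0,1)$. We regard $q$ and $a$ as functions of $\lambda$, and extend them continuously by $q=a=0$ for $\lambda\ge1$. Define
\[
u_-:=\lambda q,\qquad u_+:=\lambda(q+1),\qquad E:=\lambda^2a,\qquad
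\bar u:=\begin{cases}\lambda M(q,a),&\lambda<1,\\0,&\lambda\ge1.\end{cases}
\]
In this subsection, a prime denotes $d/d\lambda$ at $\lambda\ne1$. From \eqref{eq:ode},
\begin{equation}\label{eq:der}
q'=-\bar u/\lambda^2,\qquad\lambda u_\pm'=u_\pm-\bar u,\qquad E'=-\bar u .
\end{equation}
Thus $u_+$ is strictly increasing, $u_-$ is strictly decreasing on $(0,1]$, and $u_+-u_-=\lambda$. Define $y_\pm$ by $u(y_\pm)=u_\pm$, and set
\[
Y_\lambda:=[y_-,y_+],\qquad\pi_\lambda(y):=\sqrt{2(\lambda u(y)+E)} .
\]
As $\lambda\downarrow0$, the intervals $Y_\lambda$ shrink to a point $y_0>0$, and $E$ increases to a finite limit $p_0^2/2$ with $p_0>0$. Since $q^2/a=u_-^2/E$, this proves Theorem \ref{th:main}.(i), with
\begin{equation}\label{eq:c}
c_*^3=4y_0^3/p_0^2=27\kappa\,y_0^3/p_0^2 .
\end{equation}

We write $\pi$ for $\pi_\lambda$. The substitution $s=u(y)/\lambda$ in the definition of $M$ shows that
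\begin{equation}\label{eq:orth}
\int_{Y_\lambda}(u-\bar u)\pi^{-3}dy=0\qquad\text{for }\lambda<1 .
\end{equation}
Let $\Lambda(y):=\inf\{\lambda>0:y\in Y_\lambda\}$ and $p(y):=\pi_{\Lambda(y)}(y)$, with $p(y_0):=p_0$. The function $p$ is continuous, and $p=\pi$ at both ends of $Y_\lambda$. By \eqref{eq:der}, $(\lambda u_\pm+E)'=2\lambda u_\pm'$. Hence
\begin{equation}\label{eq:p}
\frac{d}{du}\,\frac{p^2}2=2\Lambda,\qquad\text{while}\qquad\frac d{du}\,\frac{\pi^2}2=\lambda .
\end{equation}
Finally, define the continuous functions of $\lambda$
\[
L:=\int_{Y_\lambda}\frac{dy}\pi,\qquad V:=\int_{Y_\lambda}\frac{u\,dy}\pi,\qquad N:=\int_{Y_\lambda}(\pi-p)\,dy,\qquad x_\pm:=\int_{y_0}^{y_\pm}\frac{dy}p .
\]

\begin{lemma}\label{lem:fam}
{\rm(i)} For each $\lambda$ there is $\hat y\in[y_-,y_+)$ such that $p\ge\pi$ on $[y_-,\hat y]$ and $p\le\pi$ on $[\hat y,y_+]$.

\noindent{\rm(ii)} $\int_{Y_\lambda}(1/p-1/\pi)\,dy$ is zero for $\lambda\le1$ and non-negative for $\lambda>1$.

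\noindent{\rm(iii)} For $y\ne y_0$, we have $\int_{\Lambda(y)}^\infty\lambda^{-3}(\pi_\lambda^2-p^2)(y)\,d\lambda=\mathbf 1_{\{y>y_0\}}$. The integral of the absolute value is at most $1+\log^+\big(1/|u(y)-u(y_0)|\big)$.

\noindent{\rm(iv)} $\int_0^\infty2\lambda^{-3}N\,d\lambda=2y_0/p_0$, with absolute convergence, and $x_+(1)+\frac12L(1)=3y_0/p_0$.
\end{lemma}

\begin{proof}
(i) As a function of $u$, $(p^2-\pi^2)/2$ vanishes at both ends of $Y_\lambda$ and has derivative $2\Lambda-\lambda$. Now $\Lambda$ decreases to $0$ on $[y_-,y_0]$ and increases to $\lambda$ on $[y_0,y_+]$. So the derivative has successive signs $+,-,+$, the first possibly missing. This gives (i).

(ii) The integral tends to $0$ with $\lambda$. Its derivative is $\int_{Y_\lambda}(u-\bar u)\pi^{-3}dy$, which is zero for $\lambda<1$ and positive for $\lambda>1$.

(iii) We have $\partial_\lambda\pi^2=2(u-\bar u)$. Integration by parts and \eqref{eq:der} turn the integral into
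\[
\int_\Lambda^\infty\lambda^{-2}(u-\bar u)\,d\lambda=u/\Lambda-q(\Lambda).
\]
This equals $0$ if $y=y_-(\Lambda)$ and $1$ if $y=y_+(\Lambda)$. The absolute integral is at most $\int_\Lambda^\infty\lambda^{-2}|u-\bar u|\,d\lambda$. To bound it, use $|u-\bar u|\le\lambda$ for $\lambda<1$, $|u-\bar u|=u\le\Lambda\vee1$ for $\lambda>1$, and $\Lambda\ge|u(y)-u(y_0)|$.

(iv) Put $A:=u_+x_+'-u_-x_-'$. Write $\lambda u=\pi^2/2-E$, and use \eqref{eq:orth} if $\lambda<1$ and $E=0$ otherwise. This gives
\[
N'=\int_{Y_\lambda}\frac{u-\bar u}\pi\,dy=V-\bar uL,\qquad\int_{Y_\lambda}\frac{\lambda u(u-\bar u)}{\pi^3}\,dy=\frac{N'}2 .
\]
Now differentiate $V$, and separately integrate $\partial_y[y(u-\bar u)/\pi]$ over $Y_\lambda$. With \eqref{eq:der}, we find
\[
V'=A-\frac{N'}{2\lambda},\qquad\frac32\lambda A=\frac32V+\frac14N' .
\]
Hence $N'=-3\lambda^2(V/\lambda)'$.

As $\lambda\to0$, we have $L/\lambda\to1/(p_0\sqrt{y_0})$, so both $V/\lambda$ and $qL$ tend to $2y_0/(3p_0)$. Also $N=O(\lambda^3)$, since $|\pi^2-p^2|\le2\lambda^2$ on $Y_\lambda$. For $\lambda\ge1$, direct integration gives $V/\lambda=L/7=O(\lambda^{-1/3})$, and $|N|\le y_+\pi(y_+)=O(\lambda^{5/3})$. Therefore
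\[
\int_0^\infty2\lambda^{-3}N\,d\lambda=\int_0^\infty\lambda^{-2}N'\,d\lambda=2y_0/p_0 .
\]
For $\lambda<1$, (ii) gives $L=x_+-x_-$, so $A=\lambda(x_+'+qL')$. Consequently
\[
(x_++qL)'=\frac A\lambda-\frac{\bar uL}{\lambda^2}=\frac{7N'}{6\lambda^2}=-\frac72\Big(\frac V\lambda\Big)' .
\]
So $x_++qL+7V/(2\lambda)$ is constant on $(0,1]$. Its values at $0+$ and at $1$ give the last claim.
\end{proof}

\subsection{Verification (lower bound in Theorem \ref{th:var}.(ii))}

\begin{proposition}\label{prop:ver}
If $d>0$ and $f:(-\infty,d)\to\R_+$ is convex and non-decreasing, then $K(f)\ge f(0)\,d^3/c_*^3$.
\end{proposition}

\noindent{\it Proof.}

\step{1 (reductions)} If $f(-\infty)>0$, competitors that vanish on long intervals show that $G_\lambda(f)=\infty$. Otherwise let $f_\delta:=(f-\delta)^+$. If $g$ is admissible for $f_\delta$, then $g+f-f_\delta$ is admissible for $f$. By convexity of $u$, it gives a value of $\J_\lambda$ at least as large. So $K(f)\ge K(f_\delta)$, and we may assume that $f$ vanishes on a half-line.

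A change of variables gives $K(\alpha f(\cdot/\beta))=\alpha\beta^3K(f)$ for $\alpha,\beta>0$. We may thus assume that $f(0)=y_0$ and $d=3y_0/p_0$. By \eqref{eq:c}, we must prove that $\kappa K(f)\ge y_0/p_0$.

Fix $b\in(0,d)$. For $y\ge0$, let $X(y):=\sup\{x\le b:f(x)\le y\}$ and $\xi:=dX/dy$. Then $\xi$ is non-increasing and integrable. It is bounded away from zero on $(0,f(b))$, it vanishes beyond $f(b)$, and $\int_{y_0}^\infty\xi=b$. We claim that
\begin{equation}\label{eq:lin}
G_\lambda(f)\ge\int_{Y_\lambda}\Big[p-\pi-\tfrac12(p^2-\pi^2)\xi\Big]dy\qquad\text{for all }\lambda>0 .
\end{equation}
Granting this, integrate against $2\lambda^{-3}d\lambda$. Lemma \ref{lem:fam}.(iii)--(iv) and Fubini's theorem give $\kappa K(f)\ge b-2y_0/p_0$. Letting $b\uparrow d$ completes the proof. It remains to prove \eqref{eq:lin}.

\step{2 (an auxiliary inequality)} Fix $\lambda$. For $\gamma\ge\gamma_0:=-\pi(y_-)^2$, put $\rho:=\sqrt{\pi^2+\gamma}$ and $\tilde\rho:=\sqrt{p^2+\gamma}$ on $Y_\lambda$. We show that
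\begin{equation}\label{eq:gamma}
\int_{Y_\lambda}(\tilde\rho-\rho)\,dy\ge\int_{Y_\lambda}(p-\pi)\,dy .
\end{equation}
We have $(\tilde\rho-\rho)-(p-\pi)=\int_\pi^pk(t)\,t^{-2}dt$, where
\[
k(t):=t^2\Big(\frac t{\sqrt{t^2+\gamma}}-1\Big)=-\frac\gamma{z(1+z)},\qquad z:=\sqrt{1+\gamma/t^2}.
\]
The function $k$ is non-increasing, for either sign of $\gamma$. Let $\hat t:=\pi(\hat y)=p(\hat y)$. Since $p$ and $\pi$ increase, we have $\pi\le p\le\hat t$ to the left of $\hat y$, and $\hat t\le p\le\pi$ to its right. In both cases
\[
\int_\pi^pk(t)\,t^{-2}dt\ge k(\hat t)\,(1/\pi-1/p).
\]
By Lemma \ref{lem:fam}.(ii), the right side has integral zero if $\lambda\le1$. If $\lambda>1$, then $\gamma\ge0$ and $k\le0$, so its integral is non-negative. This proves \eqref{eq:gamma}.

Letting $\gamma\to\infty$ gives $\int_{Y_\lambda}(p-\pi)\le0$. If $f(b)\le\hat y$, then also $(p^2-\pi^2)\xi\ge0$ on $Y_\lambda$, and \eqref{eq:lin} follows from $G_\lambda\ge0$. Assume from now on that $f(b)>\hat y$.

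\step{3 (a competitor)} We use running minima, as in isotonic regression. Let $H(y):=\int_{y_-}^y1/\rho-X(y)$. Let $H_-$ and $H_+$ be its minima on $[y_-,\hat y]$ and on $[\hat y,y_+]$. Both are continuous in $\gamma\ge\gamma_0$, and $H_+<H_-$ for large $\gamma$. So we can choose $\gamma$ such that either
\[
\text{(A)}\quad H_+=H_-,\qquad\text{or}\qquad\text{(B)}\quad\gamma=\gamma_0\ \text{ and }\ H_+<H_- .
\]
For $y\ge\hat y$, set $\hat H(y):=\min_{[y,y_+]}H$. For $y\le\hat y$, set $\hat H(y):=\min_{[y_-,y]}H$ in case (A), and $\hat H(y):=H_+$ in case (B). Then $\hat H$ is absolutely continuous and $\hat H\le H$. It is locally constant on the set $O:=\{\hat H<H\}$, which lies below $y_1:=y_+\wedge f(b)$. Almost everywhere outside $O$, we have $1/\rho-\xi=d\hat H/dy$. Hence
\begin{equation}\label{eq:contact}
\rho\xi\ge1\ \text{ a.e. on }[y_-,\hat y]\setminus O,\qquad\rho\xi\le1\ \text{ a.e. on }[\hat y,y_+]\setminus O .
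\end{equation}

On $[y_-,y_1]$, let $\tilde X:=X+H-\hat H\ge X$. Its derivative is $1/\rho$ on $O$ and $\xi$ a.e.\ elsewhere, and $\tilde X(y_1)=X(y_1)$. Define $g:=\tilde X^{-1}$ on $[\tilde X(y_-),X(y_1)]$, $g:=y_-$ on $[X(y_-),\tilde X(y_-)]$, and $g:=f$ elsewhere. Then $g$ is admissible.

In $\J_\lambda(f,g)$ we may replace $\lambda u$ by $\rho^2/2$, since they differ by a constant. The flat piece of $g$ then contributes nothing, because it occurs only in case (B), where $\rho(y_-)=0$. Changing variables from $x$ to $y$, we obtain
\[
\J_\lambda(f,g)=\int_O\frac{(1-\rho\xi)^2}{2\xi}\,dy .
\]
Now let $R:=(\tilde\rho-\rho)\big(1-\frac12(\tilde\rho+\rho)\xi\big)=\tilde\rho-\rho-\frac12(p^2-\pi^2)\xi$. On $O$,
\[
\frac{(1-\rho\xi)^2}{2\xi}-R=\frac{(1-\tilde\rho\xi)^2}{2\xi}\ge0 .
\]
Outside $O$, we have $R\le0$ a.e., by \eqref{eq:contact} and Lemma \ref{lem:fam}.(i). So $G_\lambda(f)\ge\int_{Y_\lambda}R$, and \eqref{eq:gamma} yields \eqref{eq:lin}. \qed

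\subsection{Towers, walls and piers}

We build stacks from the top down. \emph{Site} $j\in\Z$ is the abscissa $2j/3$. A \emph{single} block is centred at a site. A \emph{pair} block is centred midway between two neighbouring sites, and extends $1/6$ beyond each of them. A \emph{load} is a vector $F\ge0$ of forces at the sites. An arrangement of blocks \emph{carries $F$ to $F'$} if non-negative contact forces put all its blocks in equilibrium when $F$ presses on its top level and $F'$ supports its bottom level.

Write $\Delta Z_j:=Z_{j+1}-2Z_j+Z_{j-1}$. The discrete potential $\Pc v(j):=\sum_i(j-i)^+v_i$ satisfies $\Delta\Pc v=v$. If $v$ is supported in $[j_-,j_+]$ and has zero sum and zero first moment, then $\Pc v$ vanishes for $j\le j_-$ and for $j\ge j_+$.

A \emph{tower} repeats at each level either one pair block (two sites) or the row pair--single--pair (five sites). It carries any $F$ to $F+W$, where each single block adds $1$ to its site and each pair block adds $\frac12$ to both of its sites. Any run of at least four sites can be covered by towers.

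A \emph{wall} on sites $1,\dots,p$, with $p\ge4$ even, has $2T$ levels, counted from the top. The odd levels have single blocks at $1$ and $p$, and pairs $(2,3),\dots,(p-2,p-1)$. The even levels have pairs $(1,2),\dots,(p-1,p)$. Its weight vector is $W_j=T$ for $1<j<p$, and $W_1=W_p=3T/2$.

\begin{lemma}\label{lem:wall}
Let $Z$ vanish outside $\{2,\dots,p-1\}$, and let $F$ and $F':=F+W-\Delta Z$ be loads. Assume that

{\rm(a)} $(2T-1)\min(F_j,F_j')\ge4|Z_j|+|Z_{j+1}-Z_j|+|Z_j-Z_{j-1}|$ for $1<j<p$;

{\rm(b)} $F_1\ge3T$ or $Z_2\le0$; and $F_p\ge3T$ or $Z_{p-1}\le0$.

\noindent Then the wall carries $F$ to $F'$.
\end{lemma}

\begin{proof}
Let $\mu:=\frac{2Z}{3(2T-1)}$. Set $\mu^k:=\mu$ for $0<k<2T$, and $\mu^0=\mu^{2T}:=0$. Starting from $F^0=F$, define the forces $F^k$ under level $k$ as follows. A single block adds $1$ to the force at its site. For a pair $(j,j+1)$,
\[
F_j^k:=F_j^{k-1}+\tfrac12-Q,\qquad F_{j+1}^k:=F_{j+1}^{k-1}+\tfrac12+Q,
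\]
where $Q:=\frac32\big(\mu^{k-1}_{j+1}-\mu_j^{k-1}+\mu^k_{j+1}-\mu_j^k\big)$. Apply $F_j^k$ at signed distance $\mu_j^k/F_j^k$ from site $j$, measured towards the centre of the upper of the two blocks in contact. If $\mu_j^k=0$, apply it at the site. The formula for $Q$ is then exactly the balance of moments for the pair block.

For each $j$, the values of $Q$ over all pairs $(j,j+1)$ add up to $Z_{j+1}-Z_j$. So $F^{2T}=F'$. The contact segment at site $j$ contains all points within distance $1/6$ of the site. It thus remains to check that $F_j^k\ge6|\mu_j|$ for $0<k<2T$.

For $1<j<p$ we have
\[
F_j^k=F_j+\frac k2-\frac{n_+(Z_{j+1}-Z_j)-n_-(Z_j-Z_{j-1})}{2T-1},\qquad\{n_+,n_-\}=\{k-1,k\}.
\]
Each of $n_\pm/(2T-1)$ is within $1/(2T-1)$ of $k/(2T)$. Comparing $F_j^k$ with $(1-\frac k{2T})F_j+\frac k{2T}F_j'$ and using (a), we get $F_j^k\ge4|Z_j|/(2T-1)=6|\mu_j|$.

At site $1$, the odd levels add $1$. The even levels add $\frac12-3\mu_2$, except the last, which adds $\frac12-\frac32\mu_2$. If $\mu_2\le1$, then (b) gives $F_1^k\ge0$. If $\mu_2>1$, then $F_1^k$ decreases along even $k$, so $F_1^k\ge F_1'\ge0$ for all $k$. Site $p$ is symmetric.
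\end{proof}

Forces must also cross the levels at which we do not wish to move them. The next lemma does this with few blocks.

\begin{lemma}\label{lem:pier}
For each even $P\ge4$ there is $C_P$ with the following property. For every $T\ge C_P$ there is an arrangement of $n_T\le2T+C_P$ blocks on $P$ consecutive sites and $2T$ levels, called a \emph{pier}, which carries $F$ to $(F_j+n_T/P)_j$ whenever $\max_j|F_j-\Phi|\le\Phi/C_P$ for some $\Phi\ge C_PT$.
\end{lemma}

\begin{proof}
From the top, place walls on the $P,P-2,\dots,4$ central sites, then a tower on the two central sites, and then walls on the $4,\dots,P$ central sites. Each wall has $2T_P$ levels, with $T_P$ chosen below, and the tower has the remaining levels.

Between two consecutive pieces, prescribe the load that is supported on their common sites, is affine in $j$ there, and has the sum and first moment required for equilibrium of everything above. By symmetry, the final load $F+n_T/P$ also has the required sum and moment. If $C_P$ is large given $T_P$, all these loads lie between $\Phi/2$ and $P\Phi$ on their supports, and all weights are at most $\Phi$.

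For each wall, $Z$ is then the potential of a vector bounded by $3P\Phi$, with zero sum and zero first moment. So $|Z|\le3P^3\Phi$, and (a) holds for some $T_P$ depending only on $P$. In the upper walls, the end loads exceed $3T_P$. In the lower walls they are zero, and $Z_2=W_1-F_1'\le0$; likewise $Z_{p-1}\le0$. So (b) holds too.
\end{proof}

Walls and piers extend $1/2$ beyond their extreme sites, and towers extend $1/6$. Since $1/2+1/6=2/3$, a tower can stand next to any of the three.

\subsection{From continuous plans to stacks}

\begin{definition}
A \emph{plan} on $[t_0,t_1]$ consists of continuous functions $l<r$, with $l$ non-decreasing and $r$ non-increasing, and of functions $m,\sigma,\psi$ on $\{l(t)\le x\le r(t)\}$, with $m$ continuous and positive. The time interval is divided into finitely many closed pieces. On each piece, $l,r,m$ are $C^1$, the functions $\sigma,\psi,\psi_x,\psi_{xx}$ are continuous, $\sigma>0$ for $l<x<r$, and
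\begin{gather}
m_t=\sigma-\psi_{xx},\qquad0\le\psi\le\kappa\sigma m,\label{eq:plan}\\
\psi=0,\ \ \psi_x=m\,\dot l\ \text{ at }x=l,\qquad\psi=0,\ \ \psi_x=m\,\dot r\ \text{ at }x=r.\label{eq:planbc}
\end{gather}
\end{definition}

Here $t$ runs downwards, $m$ is the density of force and $\sigma$ is the density of blocks. The function $\psi$ is the rate at which the blocks lower the potential of the force. We shall use one simple observation twice. If the upper bound in \eqref{eq:plan} holds only up to a factor $1+\delta$, then multiplying $(m,\sigma,\psi)$ by $1+\delta$ gives a plan.

\begin{proposition}\label{prop:plan}
For every plan,
\[
\liminf_{n\to\infty}\frac{D(n)^3}n\ge\frac{\big(r(t_0)-r(t_1)\big)^3}{\int m(t_1,x)\,dx}.
\]
\end{proposition}

\noindent{\it Proof.}

\step{1 (strict inequalities)} Let $\delta>0$ and $b:=(x-l)^2(r-x)^2$. Replace $(\sigma,\psi)$ by $(\sigma+\eps b_{xx},\psi+\eps b)$. Near $l$ and $r$ we have $b<\kappa b_{xx}m$, and elsewhere $\sigma$ is bounded below. So, for small $\eps$, the new functions satisfy $\sigma>0$ and $\psi<(1+\delta)\kappa\sigma m$ on the closed domain. Now multiply by $1+\delta$. As $\delta$ is arbitrary, we may assume that $\sigma$ and $\kappa\sigma m-\psi$ are bounded below by a positive constant. By a linear change of time, we may also assume that $|\dot l|,|\dot r|\le\frac12$.

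We shall choose $\eta$ small, then $S$ large, then $P$ large, and finally let $h\to0$. Constants $C$ depend only on the plan. The symbols $O$ and $o$ refer to $h\to0$, and may depend on $\eta,S,P$.

\step{2 (discretization)} Let $h:=(r(t_0)-l(t_0))/(2k)$ with $k$ a large integer. Let site $j$ represent the point $x_j:=l(t_0)+(j-\frac12)h$, and put $e_j(x):=(1-|x-x_j|/h)^+$. Cut each piece of the plan into \emph{cycles} $[t^i,t^{i+1}]$ of lengths $\tau_i\in[h/2,h]$. Extend $m,\sigma,\psi$ by zero and set
\[
\bar F_j^i:=\frac{2\kappa}{h^3}\int m(t^i,\cdot)e_j,\qquad
\bar W_j^i:=\frac{2\kappa}{h^3}\int_{t^i}^{t^{i+1}}\!\!\int\sigma e_j,\qquad
\bar Z_j^i:=\frac{2\kappa}{h^4}\int_{t^i}^{t^{i+1}}\!\!\psi(t,x_j)\,dt .
\]
By \eqref{eq:plan}, \eqref{eq:planbc} and integration by parts, $\bar F^{i+1}=\bar F^i+\bar W^i-\Delta\bar Z^i$ holds exactly.

The sites of cycle $i$ are $j_-,\dots,j_+$, where $x_{j_-}\le l(t^i)<x_{j_-+1}$ and $x_{j_+-1}<r(t^i)\le x_{j_+}$. Those at distance at least $3$ from $j_\pm$ form the \emph{bulk}. The vectors $\bar F^i,\bar F^{i+1},\bar W^i,\bar Z^i$ vanish outside $[j_-,j_+]$, and $\bar Z^i$ also vanishes at $j_\pm$. Since $l$ and $r$ move by at most $h/2$ during the cycle, $\bar F^i_j$ and $\bar F^{i+1}_j$ are at least $h^{-2}/C$ for $j_-<j<j_+$.

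\step{3 (the blocks)} Cut $[l(t_0),r(t_0)]$ into $k$ cells of length $2h$. On the two sites of each cell, place a tower of $\lceil2\kappa h^{-3}\int_{\rm cell}m(t_0,\cdot)\rceil$ pair blocks. These towers share their bottom level and form the top of the stack. Let $F^0$ be the load that they produce, and $R^0:=F^0-\bar F^0$. Since $m$ is Lipschitz, a comparison cell by cell gives
\begin{equation}\label{eq:R0}
R^0_j=O(h^{-1})\text{ in the bulk},\qquad\sum_jR^0_j=O(h^{-1}),\qquad\Pc R^0=O(h^{-2})\text{ on }[j_-,j_+].
\end{equation}

Underneath, each cycle contributes $S$ successive layers. For $s=1,\dots,S$, let $U_s\subset[0,1]$ be the set of points within distance $\frac1{2S}+\frac1{S^2}$ of $s/S$ modulo $1$. Thus $U_S$ consists of two short intervals at the ends of $[0,1]$, and the other $U_s$ avoid the ends. Let $(\chi_s)$ be a smooth partition of unity subordinate to the relative interiors of the $U_s$. Transfer these objects affinely to $[j_-,j_+]$.

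Layer $s$ has $2T_s$ levels, where
\[
T_s:=\Big\lceil2\kappa h^{-2}\tau_i\max_{j\in U_s}\sigma(t^i,x_j)\Big\rceil,\qquad h^{-1}/C\le T_s\le Ch^{-1}.
\]
It has a wall on each component of $U_s$, with one site added at an inner end if parity requires it. Each remaining run of sites is filled with piers of width $P$, separated by two-site towers. At both ends of the run we use towers only, on at least $4$ and at most $O(1)$ sites.

Let $W^i$ be the sum of the weight vectors of the $S$ layers, so that $W^i_j=O(h^{-1})$. The piers and towers of the cycle weigh at most $(CS/P+o(1))h^{-2}$ in total. The set $U_S$ and the overlaps of the $U_s$ cover a fraction at most $C/S$ of the sites. Since $\sigma$ is uniformly continuous on each piece, we can choose $S$ and then $P$ such that, for small $h$ and every cycle,
\begin{equation}\label{eq:W}
\sum_j|W_j^i-\bar W_j^i|\le\eta h^{-2},\qquad\sum_{s<S}T_s\ge3T_S .
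\end{equation}

\step{4 (the loads)} Fix a smooth $\theta\ge0$, not identically zero, with compact support in $(l(t_1),r(t_1))$. For $i\ge1$, let $R^i_j:=(A_i+B_ix_j)\theta(x_j)$, where $A_i,B_i$ are chosen so that $R^i$ has the same sum and first moment as $R^0+\sum_{i'<i}(W^{i'}-\bar W^{i'})$. Define
\[
F^i:=\bar F^i+R^i,\qquad Z^i:=\Pc(F^i+W^i-F^{i+1})=\bar Z^i+\Pc\big(W^i-\bar W^i+R^i-R^{i+1}\big).
\]
Then $Z^i$ vanishes for $j\le j_-$ and for $j\ge j_+$. There are at most $C/h$ cycles and $C/h$ sites. So \eqref{eq:R0} and \eqref{eq:W} give, for small $h$,
\begin{equation}\label{eq:err}
|R^i_j|\le C\eta h^{-2}\quad(i\ge1),\qquad|Z_j^i-\bar Z_j^i|\le C\eta h^{-3}\quad(i\ge0).
\end{equation}
In particular $F^i\ge0$ for small $\eta$. Note also that $F^{i+1}$ vanishes outside the sites of the next cycle.

Within cycle $i$, we ask layer $s$ to add its own weight vector and $-\Delta(\chi_sZ^i)$ to the load. The $S$ layers then lead from $F^i$ to $F^{i+1}$.

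\step{5 (equilibrium)} The vector $\Delta Z^i=F^i+W^i-F^{i+1}$ is $O(h^{-1})$ in the bulk and $O(h^{-2})$ at the six other sites. Hence the first differences of $Z^i$ are $O(h^{-2})$, and $Z^i=O(h^{-3})$. The same three bounds hold for $\chi_sZ^i$.

So, in the bulk, every intermediate load equals $F^i+O(h^{-1})$. It is of order $h^{-2}$, and it varies by $O(h^{-1})$ between neighbouring sites. Lemma \ref{lem:pier} therefore applies to all the piers. Outside the bulk, layers $1,\dots,S-1$ only add weight.

We now check Lemma \ref{lem:wall} for the walls. At a bulk site, evaluate $m,\sigma,\psi$ at $(t^i,x_j)$. By \eqref{eq:err}, the left side of (a) is at least
\[
8\kappa h^{-4}\tau_i\big(\kappa\sigma m-C\eta-o(1)\big),
\]
and the right side is at most $8\kappa h^{-4}\tau_i(\psi+C\eta+o(1))$. So (a) holds for small $\eta$, by Step 1. At distance $1$ or $2$ from $j_\pm$, the left side is at least $h^{-3}/C$ and the right side is $O(h^{-2})$.

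Condition (b) holds at the wall ends inside the bulk, because $\chi_s$ vanishes near them. The sites $j_\pm$ belong to a wall only in layer $S$. By then they have received the weight $\sum_{s<S}T_s\ge3T_S$, so (b) holds there as well.

\step{6 (conclusion)} Put the table under the last layer, with its edge at the last site. The stack is balanced. Its overhang is at least $\frac2{3h}(r(t_0)-r(t_1))-O(1)$. Its number of blocks is the total final load. Since $2\kappa=(2/3)^3$, this is at most $(\frac2{3h})^3\big(\int m(t_1,\cdot)+C\eta\big)$. Consecutive values of $h$ have ratio tending to $1$, the function $D$ is non-decreasing, and $\eta$ is arbitrarily small. The proposition follows. \qed

\subsection{The optimal plan (Theorems \ref{th:main}.(ii) and \ref{th:var}.(ii))}\label{sec:opt}

Theorem \ref{th:var}.(i) and Proposition \ref{prop:ver} give $\limsup D(n)^3/n\le c_*^3$. For the reverse bound, we build a plan in three pieces.

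\step{1 (the lower piece)} Fix $0<\lambda_2<\lambda_1<1$, and let $t=1/\lambda$ range over $[1/\lambda_1,1/\lambda_2]$. Put $l:=x_-$ and $r:=x_+$, so that $r-l=L$ by Lemma \ref{lem:fam}.(ii). Let $g(t,\cdot)$ solve $g_x=\pi_\lambda(g)$ with $g(t,l)=y_-$. Then $g$ is smooth and positive, $g(t,r)=y_+$, and $g_{xx}=\sqrt g/t$. Define
\[
m:=\frac{t\sqrt g}\kappa=\frac{t^2g_{xx}}\kappa,\qquad\sigma:=\frac{t\,g_t}{\kappa\sqrt g},\qquad\psi:=\frac{t^2g_t}\kappa=\kappa\sigma m .
\]
Differentiating $g_{xx}=\sqrt g/t$ in $t$ gives
\begin{equation}\label{eq:gt}
(g_t)_{xx}-\frac{g_t}{2t\sqrt g}=-\frac{\sqrt g}{t^2}<0,
\end{equation}
and this is equivalent to $m_t=\sigma-\psi_{xx}$.

Since $\dot y_+=\pi(y_+)\dot r$, differentiating $g(t,r)=y_+$ gives $g_t=0$ at $r$. Differentiating $g_x(t,r)^2=p(y_+)^2$ and using \eqref{eq:p} gives $g_{xt}+g_{xx}\dot r=2g_{xx}\dot r$, that is, $\psi_x=m\dot r$. The same computations apply at $l$. By \eqref{eq:gt} and the maximum principle, $g_t>0$ for $l<x<r$. So we have a plan. Its mass is
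\begin{equation}\label{eq:mass}
\int m\,dx=\frac{\pi(y_+)-\pi(y_-)}{\kappa\lambda^2}=\frac2{\kappa(\pi(y_+)+\pi(y_-))}\longrightarrow\frac1{\kappa p_0}\qquad(\lambda\to0).
\end{equation}
Let $[l_1,r_1]$ and $m_1$ be its initial interval and density. From $g_x\ge\sqrt{2\lambda u(g)}$ and $g(t,l)>0$, we get
\begin{equation}\label{eq:dom}
m_1(x)>\frac{(x-l_1)^2}{12\kappa}\qquad\text{on }[l_1,r_1].
\end{equation}

\step{2 (the upper piece)} Let $d_1:=r_1+\frac12L(\lambda_1)$. Use a new time variable $t\in[t_0,\frac12L(\lambda_1)]$, with $t_0>0$. Set $l:=l_1$, $r:=d_1-t$, $\zeta:=d_1-x$, and
\[
m:=\frac{((3t-\zeta)^+)^2}{12\kappa},\qquad\sigma:=\frac{(3t-\zeta)^+(\zeta-t)}{2\kappa t},\qquad\psi:=\kappa\sigma m .
\]
Direct differentiation verifies \eqref{eq:plan} and \eqref{eq:planbc}. The final density is the right side of \eqref{eq:dom}.

We still need $m$ and $\sigma$ to be positive. Take a smooth $\theta\ge0$ on $[1,\infty)$ with $\theta(s)=s-1$ near $1$ and $\theta=0$ on $[2,\infty)$. Replace $(m,\sigma,\psi)$ by
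\[
\big(m+\eps t,\ \ \sigma+\eps+\eps\theta''(\zeta/t),\ \ \psi+\eps t^2\theta(\zeta/t)\big).
\]
The equation and the boundary conditions are preserved. We have $t^2\theta\le C\psi$ and $|\theta''|\le C\sigma$, with $C$ depending on $t_0$. So the inequality in \eqref{eq:plan} holds up to a factor $1+O(\eps)$.

\step{3 (junction)} For small $\eps$, \eqref{eq:dom} shows that the final density of the upper piece lies strictly below $m_1$. Join the two densities by linear interpolation in time on $[l_1,r_1]$, with $\psi=0$ and $\sigma=m_t>0$. After multiplication by $1+O(\eps)$, the three pieces form a plan.

Apply Proposition \ref{prop:plan}. Let $\eps\to0$, then $t_0\to0$, $\lambda_1\to1$ and $\lambda_2\to0$. The total displacement of $r$ tends to $x_+(1)+\frac12L(1)$, which equals $3y_0/p_0$ by Lemma \ref{lem:fam}.(iv). By \eqref{eq:mass} and \eqref{eq:c},
\[
\liminf_{n\to\infty}\frac{D(n)^3}n\ge\Big(\frac{3y_0}{p_0}\Big)^3\kappa p_0=c_*^3 .
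\]
This proves Theorem \ref{th:main}.(ii). Theorem \ref{th:var}.(i), applied to nearly optimal stacks, now gives $f\in\Cc$ with $K(f)\le c_*^{-3}$. With Proposition \ref{prop:ver}, this proves Theorem \ref{th:var}.(ii). \qed

\section{Further discussion and examples}\label{sec:disc}

\subsection{On the value of the constant (Theorem \ref{th:main}.(iii))}

Since $M<q+\frac12$, equation \eqref{eq:ode} shows that $(a+q+\frac12)/(q+\frac12)^2$ increases with $q$. It starts from $2$ and tends to $9/(2c_*^3)$. Hence $c_*^3\le9/4$. Numerically, this ratio is about $2.19$ at $q=0.2$, about $2.31$ at $q=0.5$, and about $2.42$ in the limit.

The lower bound comes from a simpler plan.

\begin{example}
For $t\ge t_0>0$, let $\dot r=-2\tanh(r/t)$ with $r(t_0)=1$, and let $l=-r$. Then
\[
m=\frac{t^2}\kappa,\qquad\sigma=\frac{2t}\kappa\Big(1-\frac{\cosh(x/t)}{\cosh(r/t)}\Big),\qquad\psi=\kappa\sigma m
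\]
define a plan on every interval $[t_0,t_1]$. The variable $s:=r/t$ decreases from $1/t_0$ to $0$. Put $w:=\sqrt{1+s^2}$ and $\Phi(s):=s^2(w+1)^2/(w+2)^4$. From $\tanh s\ge s/w$ we get
\[
\frac{d\log r}{ds}=\frac{2\tanh s}{s(s+2\tanh s)}\ge\frac2{s(w+2)}=\frac13\frac{d\log\Phi}{ds}.
\]
So $r^3\le\Phi(s)/\Phi(1/t_0)$, and $r\to0$ as $t\to\infty$. Since $\Phi(s)\le4s^2/81$, the mass $2r^3/(\kappa s^2)$ is at most $2/(3\Phi(1/t_0))$. Finally $\Phi(\infty)=1$, so Proposition \ref{prop:plan} gives $c_*^3\ge3/2$. This completes the proof of Theorem \ref{th:main}.
\end{example}

\subsection{On the structure of good stacks}

The large stacks of \cite{PZ} are brick walls, in which the ends of all the blocks lie on a translate of $\frac12\Z$. Such stacks cannot be asymptotically optimal. Indeed, for them $j_i\le1$ in Section \ref{sec:limit}, so the first bound in \eqref{eq:one} is at most $\frac{27}{32}\eps^3b_i^+$. Their overhang is therefore at most $\big((27/32)^{1/3}c_*+o(1)\big)n^{1/3}$. Equality in \eqref{eq:cap} and \eqref{eq:one} requires two kinks that cut the block into thirds. This is the origin of the gaps of length $1/3$ in our walls.

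Finally, the limit has the same form as in \cite{RTT}. Let $f_*$ solve $f_*'=p(f_*)$ with $f_*(0)=y_0$, and extend the function $g$ of Section \ref{sec:opt} by $f_*$ outside $[l,r]$. By \eqref{eq:p}, $f_*''=2\Lambda(f_*)\sqrt{f_*}$. So, for $t>1$ and away from the two free boundaries,
\[
\min\big\{\,g_{xx}-t^{-1}\sqrt g,\ \ g_t\,\big\}=0\qquad\text{on }\{f_*>0\}.
\]
As for the Root embedding with full marginals, a second-order equation is coupled with a monotonicity constraint in the parameter that labels the stages. The walls of the stack occupy the region where $g_t>0$.

\end{document}
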